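\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{MT}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\As}{(A,\sigma)}
\newcommand{\kx}{k^\times}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\esix}{e_3^{16}}
\newcommand{\ph}{\hat\psi}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSO}{PSO}
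\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title[Decomposable involutions of degree 16]{A criterion for the decomposability of orthogonal involutions of degree 16, via $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16W10 (11E72, 11E81, 20G41)}

\begin{abstract}
Over an arbitrary field of characteristic zero, we give a cohomological criterion for an orthogonal involution on a central simple algebra of degree 16 to be totally decomposable. The discriminant, the Clifford algebra and Garibaldi's extension of the Arason invariant are known not to suffice. We construct one more invariant, of degree 5, and prove that it is the last obstruction. We also prove that total decomposability in degree 16 descends along field extensions of odd degree. The link with $E_8$ is that an involution is totally decomposable exactly when one of the groups of type $E_8$ attached to it is split.
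\end{abstract}

\maketitle

An algebra with involution is \emph{totally decomposable} if it is a tensor product of quaternion algebras with involution. In low degree this property can be read off from cohomological invariants. An orthogonal involution of degree 4 is totally decomposable if and only if its discriminant is trivial \cite{KPS}. In degree 8 one asks in addition that a component of the Clifford algebra be split \cite[42.11]{KMRT}. For symplectic involutions of degree 8 the criterion is the vanishing of an invariant of degree 3 \cite{GPT}.

Garibaldi \cite{G} took up the case of orthogonal involutions of degree 16. Using the inclusion $\HSpin_{16}\subset E_8$, he defined an invariant $\esix\As$ that extends the Arason invariant of quadratic forms. He asked whether an involution that is adjoint to a Pfister form over the generic splitting field of $A$ must be totally decomposable \cite[Question 1.3]{G}; see also \cite{BPQ}. Becher \cite{Be} proved that this condition is necessary, and that it is sufficient when $A$ has index at most 2. But Qu\'eguiner-Mathieu and Tignol \cite{QT} gave counterexamples of index 4 and 8, on which all the invariants of degree at most 3 vanish. This left degree 16 without a criterion.

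We supply one. For $\As$ with $\esix\As=0$ we define a subgroup $D\As$ of $H^5(k,\Z/2\Z)$ and a class
\[
e_5\As\in H^5(k,\Z/2\Z)/D\As .
\]

\begin{MT}
Let $\As$ be a central simple algebra of degree $16$ with orthogonal involution over a field $k$ of characteristic zero. The following are equivalent.
\begin{enumerate}
\item $\As$ is totally decomposable.
\item $\As$ is in $I^3$ and one of its lifts to $E_8$ is split.
\item $\As$ is in $I^3$, $\esix\As=0$, and $e_5\As=0$.
\item $\As$ becomes totally decomposable over an extension of $k$ of odd degree.
\end{enumerate}
\end{MT}

There is no restriction on the index of $A$, and (3) is tested over $k$ itself. In particular, if $I^5k=0$ then the invariants of degree at most 3 already decide the question (Cor.~\ref{I5}).

The first part of the paper (\S\S\ref{lift.sec}--\ref{split.sec}) defines the lifts and proves that (1) and (2) are equivalent. The argument is an open orbit argument for a symmetric space. Geldhauser and Petrov \cite{GP} use the same device in $E_7$ to recognize Tits's construction of groups of type $E_6$.

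The second part (\S\S\ref{quad.sec}--\ref{norm.sec}) describes the lifts of a decomposable involution by means of a 9-dimensional quadratic form, and evaluates Semenov's degree 5 invariant \cite{S} on them. This evaluation is a variant of computations by Garibaldi and Semenov \cite{GS}, and we follow their method. The key new point is Prop.~\ref{norm}: Semenov's invariant is additive in the parameter that indexes the lifts, and it commutes with norms from quadratic extensions.

The third part (\S\S\ref{e5.sec}--\ref{cons.sec}) constructs $e_5$ and completes the proof, see Theorems \ref{crit} and \ref{odd}. Deducing descent in odd degree from a norm principle is an idea of Gille \cite{Gi}. We do not treat positive characteristic, which is excluded in \cite{S}, nor degrees larger than 16.

\tableofcontents

\subsection*{Notation and conventions}
All fields have characteristic zero. The symbol $\As$ always stands for a central simple $k$-algebra of degree 16 with orthogonal involution. It is \emph{in $I^3$} if $\sigma$ has trivial discriminant and one component of its Clifford algebra is split. What we call totally decomposable is called completely decomposable in \cite{G}. Statements in \cite{G} are cited by their numbers in the arXiv version.

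We write $H^n(k)$ for $H^n(k,\Z/2\Z)$, and regard $H^3(k)$ as the 2-torsion subgroup of $H^3(k,\Q/\Z(2))$. We put $\pf{a_1,\dots,a_n}=\qf{1,-a_1}\otimes\cdots\otimes\qf{1,-a_n}$. The homomorphism $e_n\colon I^nk\to H^n(k)$ is onto with kernel $I^{n+1}k$ \cite{OVV}. For standard facts on quadratic forms, see \cite{Lam}.

The split group of type $E_8$ is denoted by $E_8$, and $r(G)$ is the Rost invariant of a group $G$ of that type. Semenov \cite{S} (see also \cite[\S1]{GS}) attached to each $G$ with $r(G)=0$ a class $u(G)\in H^5(k)$. It is compatible with field extensions, and $u(G)=0$ if and only if $G$ is split by an extension of odd degree.

\part{Decomposable involutions and the split $E_8$}

\section{Lifts to $E_8$}\label{lift.sec}

\begin{para}
Let $G$ be a group of type $E_8$ over $k$. An element $\theta\in G(k)$ of order 2 is \emph{of type $D_8$} if its centralizer has that type. Over an algebraic closure $\bar k$ all such elements are conjugate, and their centralizer is the half-spin group $\HSpin_{16}$. Since $E_8$ is its own automorphism group, the pairs $(G,\theta)$ are classified by $H^1(k,\HSpin_{16})$.

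The map $H^1(k,\HSpin_{16})\to H^1(k,\PSO_{16})$ attaches to $(G,\theta)$ an algebra with involution $\As$ in $I^3$. The simply connected cover of the centralizer of $\theta$ is $\Spin\As$. We say that $(G,\theta)$, or just $G$, is a \emph{lift} of $\As$.

For $c\in\kx$, let $G_c$ be the twist of $G$ by the cocycle with values in $\{1,\theta\}$ that corresponds to $(c)\in H^1(k)$. Then $(G_c,\theta)$ is again a lift of $\As$. It depends only on the square class of $c$, and $(G_b)_c=G_{bc}$.
\end{para}

We need the following results from \cite[Lemma 4.1, \S\S5--6, Prop.~12.1(1)]{G}.

\begin{prop}[Garibaldi]\label{gar}
Suppose that $\As$ is in $I^3$.
\begin{enumerate}
\item $\As$ has a lift $(G,\theta)$, and every lift is isomorphic to $(G_c,\theta)$ for some $c\in\kx$.
\item We have $4\,r(G)=0$ and $r(G_c)=r(G)+(c)\cdot[A]$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] An isotropic group of type $E_8$ with zero Rost invariant is split.
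\end{enumerate}
\end{prop}

By definition, $\esix\As$ is the class of $r(G)$ modulo $[A]\cdot H^1(k)$. Thus $\esix\As=0$ if and only if $\As$ has a lift with zero Rost invariant. If $G$ is one such lift, then the others are the $G_c$ with $c$ in the group
\[
R(A):=\{c\in\kx \mid (c)\cdot[A]=0 \text{ in } H^3(k)\}.
\]

\begin{lem}\label{tower.lift}
Every lift of $\As$ is split by a finite tower of quadratic extensions of $k$.
\end{lem}

\begin{proof}
By Merkurjev's theorem, $A$ is Brauer-equivalent to a product of quaternion algebras, so such a tower splits $A$. Then $\sigma$ is adjoint to a quadratic form, which becomes hyperbolic over a further tower. Over the top field, the centralizer of $\theta$ contains a split torus of rank 8.
\end{proof}

\section{Clifford algebras of 9-dimensional forms}

For a 9-dimensional quadratic form $\psi$, the even Clifford algebra $C_0(\psi)$ is central simple of degree 16, and its standard involution $\tau$ is orthogonal. The pair $(C_0(\psi),\tau)$ does not change if $\psi$ is scaled, so we can always arrange that $\psi$ has determinant 1. The next lemma is well known; we include a proof.

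\begin{lem}\label{cliff}
$\As$ is totally decomposable if and only if it is isomorphic to $(C_0(\psi),\tau)$ for a $9$-dimensional form $\psi$ of determinant $1$.
\end{lem}

\begin{proof}
Suppose that $\As$ is a tensor product of four quaternion algebras with involution. In each factor choose two anticommuting generators, each symmetric or skew. The 256 monomials in these generators are a basis of $A$, and modulo scalars they form a group $M\cong\F_2^8$. Define $s\colon M\to\F_2$ by $\sigma(m)=(-1)^{s(m)}m$. Then $s(mm')+s(m)+s(m')$ is 0 or 1 according as $m$ and $m'$ commute or anticommute. So $s$ is a quadratic form, and it is nondegenerate because $A$ is central. It has 136 zeros because $\sigma$ is orthogonal, so it is hyperbolic.

The same reasoning applies to the monomials of even length in an orthogonal basis $v_1,\dots,v_9$ of a 9-dimensional form. They too give a hyperbolic quadratic space of dimension 8 over $\F_2$. Transporting the basis $v_1v_9,\dots,v_8v_9$ by an isometry, we find skew, pairwise anticommuting monomials $f_1,\dots,f_8$ that generate $A$. For $\psi=\qf{-f_1^2,\dots,-f_8^2,1}$, the rule $v_iv_9\mapsto f_i$ defines an isomorphism $(C_0(\psi),\tau)\cong\As$. Now scale $\psi$.

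Conversely, write the group of monomials of $C_0(\psi)$ as an orthogonal sum of four hyperbolic planes. These span four commuting quaternion subalgebras that generate $C_0(\psi)$, and $\tau$ restricts to an orthogonal involution on each.
\end{proof}

\section{Split lifts}\label{split.sec}

\begin{para}\label{setup}
Fix a split maximal torus $T$ of $E_8$ over $\Q$ and a Chevalley basis, normalized by $[X_\alpha,X_{-\alpha}]=H_\alpha$. Let $\theta_0\in E_8(\Q)$ be the Chevalley involution $X_\alpha\mapsto -X_{-\alpha}$. It inverts $T$, and it is of type $D_8$ because it fixes a subalgebra of dimension 120.

The root subsystem $A_8$ gives a homomorphism $\SL_9\to E_8$ with kernel $\mu_3$ that maps the diagonal torus onto $T$. We denote an element of $\SL_9$ and its image by the same letter. If the simple root vectors of $\SL_9$ are matched with elements of the Chevalley basis, then $\theta_0g\theta_0=(g^{\mathsf t})^{-1}$ for $g\in\SL_9$. As an $\SL_9$-module,
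\[
\operatorname{Lie}(E_8)=\mathfrak{sl}_9\oplus\wedge^3k^9\oplus\wedge^6k^9 .
\]

For $a=\diag(a_1,\dots,a_9)\in\SL_9(k)$, put $\theta_a:=\theta_0a$. We have
\begin{equation}\label{conj}
s^{-1}(\theta_0t)s=\theta_0ts^2\qquad(s,t\in T).
\end{equation}
Hence $\theta_a$ is conjugate to $\theta_0$ over $\bar k$, and so is of type $D_8$. It acts on $\SL_9$ by $g\mapsto a^{-1}(g^{\mathsf t})^{-1}a$, with fixed group $\SO(\psi)$ for $\psi=\qf{a_1,\dots,a_9}$. Every 9-dimensional form of determinant 1 arises in this way.

For $t\in T(k)$, the element $t^3$ is the image of a diagonal matrix in $\SL_9(k)$, because $H^1(k,\mu_3)$ is killed by 3. Taking $s=t$ in \eqref{conj} gives:
\begin{equation}\label{cube}
\text{\emph{For $t\in T(k)$, the element $\theta_0t$ is conjugate under $T(k)$ to some $\theta_a$.}}
\end{equation}
\end{para}

\begin{prop}\label{split}
The pair $(E_8,\theta_a)$ is a lift of $(C_0(\psi),\tau)$, where $\psi=\qf{a_1,\dots,a_9}$. Every pair $(G,\theta)$ with $G$ split is isomorphic to a pair $(E_8,\theta_a)$.
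\end{prop}

\begin{proof}
Let $(E_8,\theta_a)$ be a lift of $\As$. The map from $\SO(\psi)$ to the centralizer of $\theta_a$ lifts to simply connected covers, and gives a $k$-homomorphism
\[
\Spin(\psi)\to\Spin\As\to\GL_1(A).
\]
Over $\bar k$ this is a 16-dimensional representation $V$ of $\Spin_9$, and $\wedge^2V$ is the Lie algebra of the centralizer of $\theta_a$. Since $\theta_a$ inverts $T$, it interchanges $\wedge^3k^9$ and $\wedge^6k^9$. Therefore $\wedge^2V\cong\mathfrak{so}_9\oplus\wedge^3\bar k^9$, which has no nonzero fixed vector.

The irreducible representations of $\Spin_9$ of dimension at most 16 have dimensions 1, 9 and 16. If $V$ were reducible, it would have at least seven trivial summands, and $\wedge^2V$ would have a nonzero fixed vector. So $V$ is the spin representation.

It follows that over $\bar k$ there is an algebra isomorphism $C_0(\psi)\to A$ compatible with the two maps from $\Spin(\psi)$. The image of $\Spin(\psi)$ spans each algebra, so this isomorphism is unique, and hence defined over $k$. It respects the involutions, because both $\tau$ and $\sigma$ act on the image of $\Spin(\psi)$ by inversion. This proves the first claim.

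Now let $\theta\in E_8(k)$ be of type $D_8$. The Borel subgroups $B$ that are opposite to $\theta B\theta$ form an open subset of the variety of Borel subgroups. This subset is nonempty, since $\theta$ is conjugate to $\theta_0$ over $\bar k$. The variety is rational and $k$ is infinite, so there is such a $B$ defined over $k$. Then $B\cap\theta B\theta$ is a split maximal torus, and after conjugating by an element of $E_8(k)$ we may assume that it is $T$. The element $\theta$ normalizes $T$ and carries a system of positive roots to its negative, so its image in the Weyl group is $-1$. Thus $\theta=\theta_0t$ with $t\in T(k)$, and \eqref{cube} finishes the proof.
\end{proof}

Together with Lemma \ref{cliff}, this gives the equivalence of (1) and (2) in the Main Theorem.

\begin{cor}\label{splitlift}
$\As$ is totally decomposable if and only if it is in $I^3$ and has a split lift.\qed
\end{cor}

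\begin{eg}
Suppose that $\As$ is in $I^3$ and $\sigma$ is isotropic. Then all lifts are isotropic. By Prop.~\ref{gar}(3), $\As$ is totally decomposable if and only if $\esix\As=0$.
\end{eg}

\part{The lifts of a decomposable involution}

\section{Groups split by a quadratic extension}\label{quad.sec}

For $c\in\kx$ and $a$ as in \ref{setup}, let $G(c,a)$ be the twist $(E_8)_c$ formed with respect to $\theta_a$. It is split if $c$ is a square. Otherwise, put $K=k(\sqrt c)$, and write $x\mapsto\bar x$ for its nontrivial $k$-automorphism. Then $G(c,a)$ is given by the cocycle that sends this automorphism to $\theta_a$. Let $h_a$ be the $K/k$-hermitian form with matrix $a$.

The torus in the proof of (1) below goes back to Weisfeiler \cite{W}.

\begin{lem}\label{quad}
Suppose that $K=k(\sqrt c)$ is a quadratic extension of $k$.
\begin{enumerate}
\item Every group of type $E_8$ over $k$ that is split by $K$ is isomorphic to some $G(c,a)$.
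\item If $h_a$ and $h_{a'}$ are isometric, then $G(c,a)\cong G(c,a')$.
\item If $h_a$ is isotropic, then so is $G(c,a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $G_K$ be split, and let $X$ be its variety of Borel subgroups. The $k$-variety $R_{K/k}(X)$ is rational, and the condition that $B$ be opposite to $\bar B$ defines a nonempty open subset of it. So some Borel subgroup $B$ of $G_K$ satisfies this condition.

Choose an isomorphism of $G_K$ with $E_8$ over $K$ that takes the $K$-split torus $B\cap\bar B$ to $T$. The resulting cocycle is given by an element $z\in E_8(K)$ that normalizes $T$ and carries a system of positive roots to its negative. Hence $z=\theta_0t$ with $t\in T(K)$. The cocycle condition reads $1=z\bar z=t^{-1}\bar t$, so $t\in T(k)$. Now apply \eqref{cube}.

(2) Suppose that $a'=\bar g^{\mathsf t}ag$ with $g\in\GL_9(K)$. Then $\det g$ has norm 1. After multiplying $g$ on the left by the $h_a$-unitary matrix $\diag(\det g^{-1},1,\dots,1)$, we may assume that $g\in\SL_9(K)$. Then
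\[
g^{-1}\theta_a\bar g=\theta_0\,g^{\mathsf t}a\bar g=\theta_0\,\overline{a'}=\theta_{a'},
\]
so the two cocycles are cohomologous.

(3) Twisting $\SL_9\to E_8$ gives a homomorphism $\SU(h_a)\to G(c,a)$ with finite kernel.
\end{proof}

By (2), the group $G(c,a)$ depends only on the square class of $c$ and the isometry class of $\psi=\qf{a_1,\dots,a_9}$. From now on we denote it by $G(c,\psi)$. By Propositions \ref{gar} and \ref{split}, these are the lifts of $(C_0(\psi),\tau)$, and
\begin{equation}\label{rost}
r(G(c,\psi))=(c)\cdot[C_0(\psi)].
\end{equation}

The trace form $x\mapsto h_a(x,x)$ of $h_a$ is $\pf c\psi$. We will use Jacobson's theorem \cite[Ch.~10, 1.1]{Sch}: a $K/k$-hermitian form is determined by its trace form, and is isotropic exactly when its trace form is.

\section{Calculation of the degree 5 invariant}

For a 9-dimensional form $\psi$ of determinant 1, put
\[
\ph:=\psi\perp\qf{-1}.
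\]
This is a 10-dimensional form in $I^2k$, and $e_2(\ph)=[C_0(\psi)]$. So \eqref{rost} says that $r(G(c,\psi))=e_3(\pf c\ph)$.

We begin with a special family.

\begin{lem}\label{family}
For $c,x,y,z,\mu\in\kx$, put $\psi=\qf{-\mu}\pf{x,y,z}\perp\qf1$ and $G=G(c,\psi)$. Then $r(G)=0$ and
\[
u(G)=(c)\cdot(x)\cdot(y)\cdot(z)\cdot(\mu).
\]
If this symbol is zero, then $G$ is split.
\end{lem}

\begin{proof}
The form $\ph$ is in $I^3k$, so $r(G)=0$. Suppose that the symbol is zero. Then $\pf{c,x,y,z,\mu}$ is hyperbolic, and its 18-dimensional subform $\pf c\psi$ is isotropic. Either $c$ is a square, or $G$ is isotropic by Lemma \ref{quad}(3). In both cases $G$ is split, by Prop.~\ref{gar}(3).

The rule $(c,x,y,z,\mu)\mapsto u(G)$ is a cohomological invariant of $(\Z/2\Z)^5$ over $\Q$. By \cite[16.4]{GMS}, it is uniquely a linear combination, with coefficients in $H^\bullet(\Q)$, of the products of distinct classes among $(c),(x),(y),(z),(\mu)$. By the previous paragraph, it vanishes whenever one of the five arguments is 1. Hence it equals $\varepsilon\cdot(c)\cdot(x)\cdot(y)\cdot(z)\cdot(\mu)$ for some $\varepsilon\in\Z/2\Z$.

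Take $k=\R$ and all five arguments equal to $-1$. Then $\psi=\qf{1,\dots,1}$, and $G$ is the twist of $E_8$ by the Chevalley involution, that is, the compact form. It is not split by any extension of $\R$ of odd degree, so $u(G)\ne0$ and $\varepsilon=1$.
\end{proof}

\begin{prop}\label{formula}
Let $G=G(c,\psi)$, and suppose that $r(G)=0$.
\begin{enumerate}
\item In the Witt ring, $\pf c\ph=\qf\lambda\pi$ for some $\lambda\in\kx$ and some $4$-fold Pfister form $\pi$.
\item For every such $\lambda$ and $\pi$, we have $u(G)=(-\lambda)\cdot e_4(\pi)$.
\item If $u(G)=0$, then $G$ is split.
\end{enumerate}
\end{prop}

\begin{proof}
All three claims are clear if $c$ is a square, so assume that it is not.

The form $\pf c\ph$ has dimension 20 and lies in $I^4k$. By a theorem of Hoffmann \cite{H}, $I^4k$ contains no anisotropic form of dimension 18 or 20. So the anisotropic part of $\pf c\ph$ has dimension at most 16, and (1) follows from the Arason--Pfister Hauptsatz.

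The Pfister form $\pi$ is hyperbolic over $k(\sqrt c)$, so $\pi\cong\pf{c,x,y,z}$ for some $x,y,z\in\kx$. Put $\psi'=\qf\lambda\pf{x,y,z}\perp\qf1$. The forms $\pf c\psi$ and $\pf c\psi'$ are Witt-equivalent and have the same dimension, so they are isometric. By Jacobson's theorem and Lemma \ref{quad}(2), $G\cong G(c,\psi')$. Now (2) and (3) follow from Lemma \ref{family} with $\mu=-\lambda$.
\end{proof}

For the groups that concern us, this removes the odd-degree extension from Semenov's theorem.

\begin{cor}\label{tower}
Let $G$ be a lift of $\As$. If $r(G)=0$ and $u(G)=0$, then $G$ is split.
\end{cor}

\begin{proof}
By Lemma \ref{tower.lift}, $G$ is split by a tower of quadratic extensions $k\subset K_1\subset\dots\subset K_n$. We use induction on $n$, the case $n=0$ being trivial. The induction hypothesis applies over $K_1$, so $K_1$ splits $G$. By Lemma \ref{quad}(1), $G$ has the form $G(c,\psi)$, and Prop.~\ref{formula}(3) applies.
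\end{proof}

\section{A norm principle}\label{norm.sec}

In this section we fix a 9-dimensional form $\psi$ of determinant 1 over $k$. We put $A=C_0(\psi)$ and write $V$ for the 10-dimensional space underlying $\ph$. By \eqref{rost}, we may define
\[
\delta_\psi\colon R(A)\to H^5(k),\qquad \delta_\psi(c):=u(G(c,\psi)).
\]
We use the same notation over extensions of $k$.

In Prop.~\ref{formula}, the class $e_4(\pi)$ is additive in $c$, but the scalar $\lambda$ varies with $c$. The next lemma provides enough choices of $\lambda$ that one of them serves for several values of $c$ at once.

\begin{lem}\label{codim}
For each $c\in R(A)$ there is a subspace $W_c$ of $V$, of codimension at most $2$, such that
\[
\delta_\psi(c)=(-\ph(v))\cdot e_4(\pf c\ph)\quad\text{for every $v\in W_c$ with $\ph(v)\ne0$.}
\]
\end{lem}

\begin{proof}
If $c$ is a square, take $W_c=V$. Otherwise put $K=k(\sqrt c)$, and let $h$ be the hermitian form on $V\otimes K$ that extends $\ph$. Its trace form $\pf c\ph$ is the sum of $\qf\lambda\pi$ and two hyperbolic planes, in the notation of Prop.~\ref{formula}. So $h$ has a nonzero isotropic vector $w=v_1+\sqrt c\,v_2$ with $v_1,v_2\in V$. The hermitian form induced by $h$ on $w^\perp/Kw$ has trace form $\qf\lambda\pi$.

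Let $W_c$ consist of the vectors of $V$ that are orthogonal to $v_1$ and $v_2$. Each $v\in W_c$ lies in $w^\perp$, so $\ph(v)=h(v,v)$ is a value of $\qf\lambda\pi$. If this value is nonzero, then $\qf\lambda\pi\cong\qf{\ph(v)}\pi$, because $\pi$ is a Pfister form. Apply Prop.~\ref{formula}(2) with $\ph(v)$ in place of $\lambda$.
\end{proof}

\begin{prop}\label{norm}
\leavevmode
\begin{enumerate}
\item The map $\delta_\psi$ is a homomorphism.
\item If $L/k$ is a quadratic extension and $c\in R(A_L)$, then $N_{L/k}(c)\in R(A)$ and
\[
\delta_\psi(N_{L/k}(c))=\cores_{L/k}\delta_\psi(c).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion of (2) is the projection formula. If $\ph$ is hyperbolic, then $\delta_\psi$ vanishes over every extension of $k$ by Prop.~\ref{formula}, and we are done. So assume that $\ph$ is not hyperbolic. As it has dimension 10 and trivial discriminant, its Witt index is then at most 3. Hence:
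\begin{equation}\label{four}
\text{\emph{Every subspace of $V$ of dimension at least $4$ contains an anisotropic vector.}}
\end{equation}

(1) Let $b,c\in R(A)$. The space $W_b\cap W_c\cap W_{bc}$ has dimension at least $10-6=4$, so it contains a vector $v$ with $\ph(v)\neq0$. In the Witt ring, $\pf{bc}=\pf b+\qf b\pf c$. Therefore
\[
e_4(\pf{bc}\ph)=e_4(\pf b\ph)+e_4(\pf c\ph).
\]
Multiplying by $(-\ph(v))$ and applying Lemma \ref{codim} three times gives $\delta_\psi(bc)=\delta_\psi(b)+\delta_\psi(c)$.

(2) Put $b=N_{L/k}(c)$. Lemma \ref{codim} over $L$ gives an $L$-subspace $W_c$ of $V\otimes L$. Its codimension over $k$ is at most 4, so $W_c\cap V$ has codimension at most 4 in $V$. By \eqref{four}, $W_c\cap W_b$ contains a vector $v\in V$ with $\ph(v)\ne0$. Note that $\ph(v)$ lies in $\kx$.

Write $L=k(\sqrt d)$, and let $s\colon L\to k$ be the linear form with $s(1)=0$ and $s(\sqrt d)=1$. The Scharlau transfer $s_*\qf1$ is a hyperbolic plane. For $c=c_0+c_1\sqrt d$, the form $s_*\qf c$ has Gram matrix $\left(\begin{smallmatrix}c_1&c_0\\c_0&c_1d\end{smallmatrix}\right)$, of determinant $-b$. So $s_*\pf c=\qf\nu\pf b$ in the Witt ring, for some $\nu\in\kx$. By Frobenius reciprocity,
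\[
s_*(\pf c\ph_L)=\qf\nu\pf b\ph .
\]
Since $e_4\circ s_*=\cores_{L/k}\circ\, e_4$ \cite[\S40]{EKM}, we obtain
\[
\cores_{L/k}\delta_\psi(c)=(-\ph(v))\cdot\cores_{L/k}e_4(\pf c\ph_L)=(-\ph(v))\cdot e_4(\pf b\ph)=\delta_\psi(b).\qedhere
\]
\end{proof}

\part{The invariant $e_5$}

\section{Definition of $e_5$, and the criterion}\label{e5.sec}

In this section, $\As$ is in $I^3$ and $\esix\As=0$. Each lift $G$ with $r(G)=0$ gives a class $u(G)\in H^5(k)$. We show that these classes form a coset of a subgroup. The device of killing symbols one at a time is taken from \cite{OVV}.

\begin{lem}\label{affine}
Let $G$ be a lift of $\As$ with $r(G)=0$. For all $b,c\in R(A)$,
\[
u(G)+u(G_b)+u(G_c)+u(G_{bc})=0 .
\]
\end{lem}

\begin{proof}
Call the sum $d$. Suppose first that one of the four groups is split. Replacing $G$ by that group permutes the four terms, so we may assume that $G$ is split. By Prop.~\ref{split}, there is a form $\psi$ with
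\[
d=\delta_\psi(b)+\delta_\psi(c)+\delta_\psi(bc),
\]
and this is zero by Prop.~\ref{norm}(1).

In general, suppose that $d\ne0$. Write each of the four terms as a sum of symbols, and let $s_1,\dots,s_m$ be all the symbols that occur. For $i=1,\dots,m$ in turn, do the following: if $s_i$ is neither 0 nor $d$ over the current field, pass to the function field of the Pfister quadric of $s_i$. The kernel of this restriction on $H^5$ is $\{0,s_i\}$ by \cite[Th.~2.1]{OVV}, so $d$ stays nonzero.

We arrive at an extension $F/k$ such that $d_F\ne0$ and each $s_i$ becomes 0 or $d_F$. Over $F$, each of the four terms is then 0 or $d_F$. They are not all equal to $d_F$, since their sum is nonzero. So one of them vanishes, and the corresponding group is split over $F$ by Cor.~\ref{tower}. The first paragraph, applied over $F$, gives $d_F=0$. This is a contradiction.
\end{proof}

\begin{defn}
Choose a lift $G$ of $\As$ with $r(G)=0$, and put
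\[
\delta\colon R(A)\to H^5(k),\qquad \delta(c):=u(G)+u(G_c).
\]
The other possible choices are the $G_b$ with $b\in R(A)$. So Lemma \ref{affine} shows that $\delta$ depends only on $\As$, and that it is a homomorphism. Let $D\As$ be its image, and define
\[
e_5\As:=u(G)\quad\in H^5(k)/D\As .
\]
\end{defn}

As a subset of $H^5(k)$, the coset $e_5\As$ is exactly the set of values of $u$ on the lifts with zero Rost invariant. In particular it does not depend on $G$. For an extension $F/k$, restriction maps $D\As$ into $D(\As\otimes F)$ and $e_5\As$ to $e_5(\As\otimes F)$.

\begin{thm}\label{crit}
An algebra with orthogonal involution $\As$ of degree $16$ is totally decomposable if and only if it is in $I^3$, $\esix\As=0$, and $e_5\As=0$.
\end{thm}

\begin{proof}
The three conditions say that $\As$ has a lift $G$ with $r(G)=0$ and $u(G)=0$. By Cor.~\ref{tower}, this is the same as having a split lift. Apply Cor.~\ref{splitlift}.
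\end{proof}

\begin{eg}
One cannot avoid dividing by $D\As$, even when $A$ is split. Take $\psi=\qf{-\mu}\pf{x,y,z}\perp\qf1$ and $\As=(C_0(\psi),\tau)$. Then $A$ is split and $R(A)=\kx$. By Lemma \ref{family},
\[
D\As=H^1(k)\cdot(x)\cdot(y)\cdot(z)\cdot(\mu).
\]
So a totally decomposable involution may have anisotropic lifts with zero Rost invariant.
\end{eg}

\section{Extensions of odd degree}

The group $D\As$ can grow when the base field is extended. So the next theorem does not follow from Th.~\ref{crit} by restriction and corestriction alone. It uses the second half of Prop.~\ref{norm}.

\begin{thm}\label{odd}
If $\As$ becomes totally decomposable over an extension $L/k$ of odd degree, then it is totally decomposable over $k$.
\end{thm}

\begin{proof}
Put $n=[L:k]$. Over $L$, the pair $\As$ is in $I^3$. The discriminant and the Brauer classes of the components of the Clifford algebra have 2-power order, so $\As$ is in $I^3$ over $k$. Fix a lift $(G,\theta)$ over $k$. By Cor.~\ref{splitlift} and Prop.~\ref{gar}(1), there is some $c\in L^\times$ such that $(G_L)_c$ is split. We will show that
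\[
G':=G_{N_{L/k}(c)}
\]
is split. By Cor.~\ref{splitlift}, this proves the theorem.

\smallskip
\noindent\emph{Step 1: $r(G')=0$.} Prop.~\ref{gar}(2) gives $r(G)_L=(c)\cdot[A_L]$. Corestricting, we find $n\,r(G)=(N_{L/k}(c))\cdot[A]$. The right side is killed by 2, $r(G)$ is killed by 4, and $n$ is odd. Hence $r(G)=(N_{L/k}(c))\cdot[A]$, and so $r(G')=0$.

\smallskip
\noindent\emph{Step 2: $u(G')=0$.} Let $M$ be the fixed field of a Sylow 2-subgroup of the absolute Galois group of $k$. Then $H^5(k)\to H^5(M)$ is injective, and every finite extension of $M$ is a tower of quadratic extensions. Write
\[
L\otimes_kM=L_1\times\dots\times L_m
\]
as a product of fields, and let $c_i\in L_i^\times$ be the image of $c$. The degrees $[L_i:M]$ are powers of 2 whose sum is odd, so we may assume that $L_1=M$.

The group $(G_M)_{c_1}$ is split. By Prop.~\ref{split}, the pair $((G_M)_{c_1},\theta)$ is isomorphic to some $(E_8,\theta_a)$ over $M$. Let $\psi$ be the corresponding 9-dimensional form over $M$, and put $b_i=c_i/c_1\in L_i^\times$. Over $L_i$, the group $G(b_i,\psi)$ is isomorphic to $(G_{L_i})_{c_i}$, which is split. So $b_i\in R(A_{L_i})$ and $\delta_\psi(b_i)=0$.

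Apply Prop.~\ref{norm}(2) along each tower $L_i/M$, and then Prop.~\ref{norm}(1). This shows that
\[
b:=\prod_{i=1}^m N_{L_i/M}(b_i)
\]
lies in $R(A_M)$ and satisfies $\delta_\psi(b)=0$. Now $N_{L/k}(c)=c_1^nb$, which has the same square class in $M$ as $c_1b$. Therefore $G'_M\cong G(b,\psi)$, and $u(G')_M=\delta_\psi(b)=0$. Thus $u(G')=0$.

\smallskip
By Cor.~\ref{tower}, $G'$ is split.
\end{proof}

Corollary \ref{splitlift} and Theorems \ref{crit} and \ref{odd} together prove the Main Theorem.

\section{Consequences for Pfister involutions}\label{cons.sec}

Let $k_A$ be the function field of the Severi--Brauer variety of $A$. Following \cite{G}, call $\As$ \emph{generically Pfister} if $\sigma$ becomes adjoint to a Pfister form over $k_A$. This holds if and only if $\As$ is in $I^3$ and $\esix\As$ vanishes over $k_A$ \cite[\S2]{G}.

If $A$ has index at most 4, then the kernel of $H^3(k,\Q/\Z(2))\to H^3(k_A,\Q/\Z(2))$ is $[A]\cdot H^1(k)$, by results of Peyre \cite{P} and Karpenko \cite{K}. In that case, $\As$ is generically Pfister if and only if it is in $I^3$ and $\esix\As=0$.

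\begin{cor}\label{I5}
Suppose that $I^5k=0$. Then $\As$ is totally decomposable if and only if it is in $I^3$ and $\esix\As=0$. In particular, if $\As$ is generically Pfister and $A$ has index at most $4$, then $\As$ is totally decomposable.
\end{cor}

\begin{proof}
We have $H^5(k)=0$, so this follows from Th.~\ref{crit}.
\end{proof}

The hypothesis holds for function fields of complex varieties of dimension at most 4. It also holds for function fields of curves and surfaces over $p$-adic fields or totally imaginary number fields.

\begin{eg}
The invariant $e_5$ is not identically zero. The example of index 4 in \cite{QT}, which is built from Hoffmann's nonsimilar half-neighbors \cite{H2}, is generically Pfister and not totally decomposable. So it has $\esix=0$, and Th.~\ref{crit} shows that it has $e_5\neq0$. On the other hand, Becher's theorem \cite{Be} implies that $e_5\As=0$ whenever it is defined and $A$ has index at most 2.
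\end{eg}

\begin{rmk}
In \cite[(16.1)]{G}, Garibaldi considered a weaker form of his question, in which the involution need only become totally decomposable over an extension of odd degree. Theorem \ref{odd} shows that, for each individual $\As$, the two forms of the question have the same answer. Theorem \ref{crit} gives that answer: a generically Pfister involution of degree 16 is totally decomposable exactly when $\esix\As$ and $e_5\As$ vanish.
\end{rmk}

\begin{thebibliography}{KMRT}

\bibitem[BPQ]{BPQ}
E.~Bayer-Fluckiger, R.~Parimala, and A.~Qu\'eguiner-Mathieu, \emph{Pfister involutions}, Proc. Indian Acad. Sci. Math. Sci. \textbf{113} (2003), 365--377.

\bibitem[Be]{Be}
K.J. Becher, \emph{A proof of the Pfister factor conjecture}, Invent. Math. \textbf{173} (2008), 1--6.

\bibitem[EKM]{EKM}
R.~Elman, N.~Karpenko, and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Colloquium Publications, vol.~56, Amer. Math. Soc., 2008.

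\bibitem[G]{G}
S.~Garibaldi, \emph{Orthogonal involutions on algebras of degree 16 and the Killing form of $E_8$}, with an appendix by K.~Zainoulline, Contemp. Math., vol.~493, Amer. Math. Soc., 2009, pp.~131--162; arXiv:0712.4133.

\bibitem[GMS]{GMS}
S.~Garibaldi, A.~Merkurjev, and J-P. Serre, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series, vol.~28, Amer. Math. Soc., 2003.

\bibitem[GPT]{GPT}
S.~Garibaldi, R.~Parimala, and J.-P. Tignol, \emph{Discriminant of symplectic involutions}, Pure Appl. Math. Q. \textbf{5} (2009), 349--374.

\bibitem[GS]{GS}
S.~Garibaldi and N.~Semenov, \emph{Degree 5 invariant of $E_8$}, Int. Math. Res. Not. (2010), 3746--3762; arXiv:0903.0304.

\bibitem[GP]{GP}
N.~Geldhauser and V.~Petrov, \emph{Tits construction and Rost invariant}, arXiv:2408.10969.

\bibitem[Gi]{Gi}
P.~Gille, \emph{La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES \textbf{86} (1997), 199--235.

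\bibitem[H1]{H}
D.W. Hoffmann, \emph{On the dimensions of anisotropic quadratic forms in $I^4$}, Invent. Math. \textbf{131} (1998), 185--198.

\bibitem[H2]{H2}
D.W. Hoffmann, \emph{Similarity of quadratic forms and half-neighbors}, J. Algebra \textbf{204} (1998), 255--280.

\bibitem[K]{K}
N.A. Karpenko, \emph{Codimension 2 cycles on Severi--Brauer varieties}, $K$-Theory \textbf{13} (1998), 305--330.

\bibitem[KMRT]{KMRT}
M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The book of involutions}, Colloquium Publications, vol.~44, Amer. Math. Soc., 1998.

\bibitem[KPS]{KPS}
M.-A. Knus, R.~Parimala, and R.~Sridharan, \emph{Involutions on rank 16 central simple algebras}, J. Indian Math. Soc. \textbf{57} (1991), 143--151.

\bibitem[Lam]{Lam}
T.Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics, vol.~67, Amer. Math. Soc., 2005.

\bibitem[OVV]{OVV}
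D.~Orlov, A.~Vishik, and V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. \textbf{165} (2007), 1--13.

\bibitem[P]{P}
E.~Peyre, \emph{Products of Severi--Brauer varieties and Galois cohomology}, Proc. Sympos. Pure Math., vol.~58.2, Amer. Math. Soc., 1995, pp.~369--401.

\bibitem[QT]{QT}
A.~Qu\'eguiner-Mathieu and J.-P. Tignol, \emph{Orthogonal involutions on central simple algebras and function fields of Severi--Brauer varieties}, Adv. Math. \textbf{336} (2018), 455--476; arXiv:1807.07045.

\bibitem[Sch]{Sch}
W.~Scharlau, \emph{Quadratic and Hermitian forms}, Grundlehren der mathematischen Wissenschaften, vol.~270, Springer, 1985.

\bibitem[S]{S}
N.~Semenov, \emph{Motivic construction of cohomological invariants}, Comment. Math. Helv. \textbf{91} (2016), 163--202; arXiv:0905.4384.

\bibitem[W]{W}
B.~Weisfeiler, \emph{Semisimple algebraic groups which are split over a quadratic extension}, Math. USSR Izv. \textbf{5} (1971), 57--72.

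\end{thebibliography}

\end{document}
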